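\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\dd}{\mathrm d}

\begin{document}
\title[Speckle and coherent backscattering]{Speckle statistics and coherent backscattering\\ for the random Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger equation with a weak, time independent Gaussian potential in dimensions $d\geq3$. At the kinetic timescale, the average Wigner transform is known to solve a linear Boltzmann equation. We prove two predictions of multiple scattering theory that this limit does not see.

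The first is the \emph{Gaussian speckle law}: the scattered wave converges in distribution to a circular complex Gaussian field. The second is \emph{coherent backscattering}: the momentum distribution of an incident plane wave develops a narrow peak in the backward direction, at whose center the multiply scattered intensity is exactly doubled. We compute the profile of this peak, and show that the scattered Fourier modes are asymptotically independent Gaussians. All results hold for arbitrarily large kinetic times.
\end{abstract}
\maketitle

\section{Introduction}

A wave in a disordered medium is a sum over multiple scattering paths. Kinetic theory adds the intensities of these paths and discards their interference. Two effects of this interference are basic to the physics of the subject \cite{AM,Go}. In a single sample, the wave forms a granular pattern called speckle, whose statistics are expected to be Gaussian. On average over samples, each path still interferes constructively with its time reversal, which should double the intensity sent back toward the source. This is coherent backscattering, the simplest manifestation of weak localization.

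Mathematically, the kinetic description was justified by Spohn \cite{Sp} for short kinetic times, and by Erd\H os and Yau \cite{EY} for all kinetic times. These theorems concern weak limits of second moments, and neither effect can be read from them. Speckle is a statement about all moments. The backscattering peak has mass of order $\lambda^{2d-2}$ at coupling $\lambda$, which is far below their error terms. To our knowledge, the two effects have been derived only in models with temporal randomness or with a paraxial approximation.

The goal of this paper is to prove both for a static medium that scatters in all directions. We use the idea by which Deng and Hani \cite{DH2} proved propagation of chaos for nonlinear waves. Higher moments are expanded into diagrams called \emph{gardens}, and the cycle space of an associated graph, the \emph{molecule}, shows that only gardens that split into couples survive.

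\subsection{The kinetic setup}
Let $d\geq3$, and let $V$ be a real, centered, stationary Gaussian field on $\R^d$ with
\[\E\, V(x)V(x')=\int_{\R^d}e^{ip\cdot(x-x')}S(p)\,\dd p,\]
where $S\geq0$ is a radial Schwartz function. Fix $k_0\in\R^d\setminus\{0\}$, and set
\[\omega(p)=\tfrac12(|p|^2-|k_0|^2),\qquad \Sp=\{p:|p|=|k_0|\},\qquad T=\lambda^{-2}.\]
We consider
\begin{equation}\label{RS}\tag{RS}
i\partial_t\psi=\omega(-i\nabla)\psi+\lambda V\psi,\qquad \psi(0,x)=a(x/T)e^{ik_0\cdot x}.
\end{equation}
The constant in $\omega$ only removes a global phase. The envelope is $a(X)=\int e^{i\xi\cdot X}\alpha(\dd\xi)$ for a finite complex measure $\alpha$. This covers Schwartz beams as well as the plane wave $a=1$. The solution is constructed in Section \ref{prelim}. The \emph{kinetic limit} is $\lambda\to0$ at time $t=\tau T$, with $\tau>0$ fixed.

Define the scattering kernel, the total rate and the self-energy by
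\begin{gather*}
\sigma(p,\dd p')=2\pi S(p'-p)\delta(\omega(p'))\,\dd p',\qquad \nu=\sigma(k_0,\Sp),\\
\Theta=\int_0^\infty\Big(\int_{\R^d} S(p-k_0)e^{-is\omega(p)}\,\dd p\Big)\dd s .
\end{gather*}
Then $2\operatorname{Re}\Theta=\nu$, and we assume $\nu>0$. The linear Boltzmann equation with velocity $p$, kernel $\sigma$ and data $|a(X)|^2\delta_{k_0}$ has the solution $e^{-\nu\tau}|a(X-\tau k_0)|^2\delta_{k_0}+f_{\rm sc}$. Its scattered part is given by
\begin{equation}\label{fsc}
\int h(p)f_{\rm sc}(\tau,X,\dd p)=e^{-\nu\tau}\sum_{m\geq1}\int\Big|a\Big(X-\sum_{j=0}^mu_jp_j\Big)\Big|^2h(p_m)\prod_{j=1}^m\sigma(p_{j-1},\dd p_j)\,\dd u_j,
\end{equation}
where $p_0=k_0$, all $u_j\geq0$, and $u_0+\cdots+u_m=\tau$.

\subsection{The speckle law}
Our first result describes the wave, on the scale of its wavelength, near a macroscopic point $X$.

\begin{thm}[Gaussian speckle]\label{main1}
For every $\tau>0$, the finite dimensional distributions of
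\[\Psi_\lambda(X,z)=e^{-iTk_0\cdot X}\psi(\tau T,TX+z),\qquad X,z\in\R^d,\]
converge as $\lambda\to0$, together with their first and second moments, to those of
\[e^{-\Theta\tau}a(X-\tau k_0)e^{ik_0\cdot z}+\Gamma(X,z).\]
Here $\Gamma$ is a centered circular complex Gaussian field. The fields $\Gamma(X,\cdot)$ for different $X$ are independent, and
\[\E\,\Gamma(X,z)\overline{\Gamma(X,z')}=\int e^{ip\cdot(z-z')}f_{\rm sc}(\tau,X,\dd p).\]
\end{thm}

Thus the Boltzmann equation and the constant $\Theta$ determine the whole local law of the wave. If $a=1$ and we then let $\tau\to\infty$, the mean disappears and $f_{\rm sc}$ becomes uniform on $\Sp$. The limit is Berry's random wave \cite{Be}, and its intensity has the exponential law.

\subsection{Coherent backscattering}
Now let $a=1$. Then $e^{-ik_0\cdot x}\psi(\tau T,x)$ is a stationary field, and we have the spectral representation
\[\psi(\tau T,x)=\int e^{ik\cdot x}Z_\lambda(\dd k),\qquad \mu_\lambda(B)=\E|Z_\lambda(B)|^2.\]
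The probability measure $\mu_\lambda$ is the momentum distribution. We examine it at resolution $T^{-1}$ near a point $k_*\in\Sp\setminus\{k_0\}$.

Let $\mathfrak m_{k_*}$ record the duration $\theta$ and the displacement $Y$ between the first and last collisions of a path with at least two collisions:
\[\int h\,\dd\mathfrak m_{k_*}=\sum_{m\geq2}\int h\Big(\sum_{j=1}^{m-1}u_j,\sum_{j=1}^{m-1}u_jp_j\Big)S(k_*-p_{m-1})\prod_{j=1}^{m-1}\sigma(p_{j-1},\dd p_j)\,\dd u_j,\]
where $p_0=k_0$ and $u_j\geq0$. Let $W(u,b)=|\int_0^ue^{-ibs}\dd s|^2$ for $u\geq0$, and $W(u,b)=0$ for $u<0$. Define
\begin{multline}\label{profile}
F_{k_*}(q)=e^{-\nu\tau}S(k_*-k_0)W(\tau,k_*\cdot q)\\
+e^{-\nu\tau}\int W(\tau-\theta,k_*\cdot q)\big[1+\mathbf 1_{k_*=-k_0}\cos(q\cdot Y)\big]\,\mathfrak m_{k_*}(\dd\theta,\dd Y).
\end{multline}

\begin{thm}[Coherent backscattering]\label{main2}
For every $\tau>0$, every $k_*\in\Sp\setminus\{k_0\}$ and every ball $Q\subset\R^d$,
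\[\lim_{\lambda\to0}\ \sup_{B\subset Q\ \mathrm{Borel}}\Big|T^{d-1}\mu_\lambda\big(k_*+T^{-1}B\big)-\int_BF_{k_*}(q)\,\dd q\Big|=0.\]
\end{thm}

Without the cosine, \eqref{profile} is continuous in $k_*$ and describes the incoherent background. The cosine occurs in the backward direction only. At $q=0$ it exactly doubles the contribution of multiple scattering.

The ratio of peak to background at $q=0$ tends to $2$ as $\tau\to\infty$. Indeed, apart from the factor $e^{-\nu\tau}$, paths with $m$ collisions contribute $c_m\tau^{m+1}$ to the background. Some $c_m$ with $m\geq2$ is positive, because $\nu>0$ allows an open interval of deflection angles. Hence single scattering becomes negligible.

The last result is the counterpart, for \eqref{RS}, of the propagation of chaos in \cite{DH2}.

\begin{thm}[Independence of Fourier modes]\label{main3}
Let $a=1$ and $\tau>0$. For $k_*\in\Sp\setminus\{k_0\}$ and bounded Borel $g$ with compact support, let
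\[Y_\lambda(k_*,g)=T^{\frac{d-1}2}\int g\big(T(k-k_*)\big)Z_\lambda(\dd k).\]
Any finite family of these variables converges in law to a centered circular complex Gaussian vector. The limiting covariance of $Y_\lambda(k_*,g)$ and $Y_\lambda(k_*',g')$ is $\mathbf 1_{k_*=k_*'}\int g\overline{g'}F_{k_*}\,\dd q$.
\end{thm}

We do not treat $d=2$, non-Gaussian potentials, or times $\tau$ that grow with $T$.

\subsection{Background literature}
The diagrams responsible for weak localization were identified by Langer and Neal \cite{LN}. The factor $1+\cos(q\cdot Y)$ is the classical prediction of \cite{AWM}. Its form in momentum space was proposed in \cite{CKM} and observed with cold atoms in \cite{Je}.

For static potentials, the results of \cite{Sp,EY} were followed by self-averaging theorems \cite{Ch,Bu}, and by quantum diffusion beyond the kinetic time \cite{ESY,He,BDH}. The average wave function was studied in \cite{CKR}; it corresponds to the mean in Theorem \ref{main1}.

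Gaussian limits of the wave itself are known when the potential decorrelates in time \cite{BKR}. They are also known in the It\^o--Schr\"odinger and paraxial models, by the work of Bal and Nair \cite{BN1,BN2}, which follows the fourth moment analysis of \cite{GS2}. Enhanced backscattering was derived in a parabolic scaling by Garnier and S\o lna \cite{GS1}. In a different regime, where the underlying classical flow is chaotic, Gaussian fields were obtained in \cite{IV}. These are the closest results that we know. In \eqref{RS} there is no preferred direction of propagation, and the wave may revisit the same scatterers.

\subsection{Idea of the proof}
We expand $\psi$ in its Dyson series. A joint cumulant of $R$ terms is a sum over connected gardens made of $R$ paths. As in \cite{DH1,DH2}, the power counting of a garden is governed by the cycle rank $\chi$ of its molecule.

Here the momentum integrals are superpositions of Gaussian integrals. Each is bounded by a negative power of a $\chi\times\chi$ determinant, and this determinant confines $\chi$ of the time variables. A garden with $n$ pairings then has size at most $C^n/n!$, even when its outgoing momenta are prescribed (after the natural normalization). There are about $2^nn!$ pairings, so this suffices for small $\tau$, much as in \cite{Sp}.

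For large $\tau$ we stop the series at an order comparable to $\log T/\log\log T$ and use unitarity, following \cite{EY}. The backscattering peak requires a remainder much smaller than $T^{-(d-1)/2}$. We obtain it from a dichotomy. Either the determinant has a large off-diagonal minor, which gains any prescribed power of $T$, or the molecule has many short cycles. The second case occurs for at most $C^n(n!)^{3/4}$ pairings. This plays the role of the classification of permutations by degree in \cite{ESY}.

The same determinant identifies the leading gardens. When the outgoing momenta are integrated, only ladders survive, which gives Gaussianity. When they are prescribed, reversed ladders survive too, which gives the peak.

\subsection{Organization of the paper}
Section \ref{prelim} constructs the solution. In Section \ref{gardens} we define gardens, state three estimates, and deduce the theorems from them. The estimates are proved in Sections \ref{molecules}--\ref{leading}.

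\section{Preliminary reductions}\label{prelim}

\subsection{Reduction to plane waves}
We use the stationary formulation of \eqref{RS}; see \cite{DS} for a systematic account. Translations of $V$ act on $L^2(\Omega)$ as a unitary group $e^{ix\cdot P}$. For the initial data $e^{ip_0\cdot x}$ we write $\psi^{p_0}(t,x)=e^{ix\cdot(p_0+P)}\varphi(t)$, where
\begin{equation}\label{fiber}
i\partial_t\varphi=\big(\omega(p_0+P)+\lambda V(0)\big)\varphi,\qquad\varphi(0)=1.
\end{equation}
Let $\|\cdot\|$ be the norm of $L^2(\Omega)$. Define $\varphi_0(t)=e^{-it\omega(p_0)}$ and
\[\varphi_n(t)=-i\lambda\int_0^te^{-i(t-s)\omega(p_0+P)}V(0)\varphi_{n-1}(s)\,\dd s.\]

\begin{lem}\label{dyson}
The series $\varphi=\sum_n\varphi_n$ converges for all $t$. It is the unique mild solution of \eqref{fiber} such that $\varphi$ and $V(0)\varphi$ are continuous in $L^2(\Omega)$. Moreover,
\begin{equation}\label{unitary}
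\Big\|\varphi(t)-\sum_{n\leq N}\varphi_n(t)\Big\|\leq C\lambda t\sqrt{N+1}\,\sup_{s\leq t}\|\varphi_N(s)\|.
\end{equation}
\end{lem}

\begin{proof}
The free evolution is unitary and preserves each Wiener chaos. Writing $V(0)$ as the sum of a creation and an annihilation operator, we have $\|V(0)g\|\leq C\sqrt{n+1}\|g\|$ if $g$ has chaos order at most $n$. Hence $\|\varphi_n(t)\|\leq(C\lambda t)^n/\sqrt{n!}$. The series therefore converges, also after multiplication by $V(0)$.

The remainder $r$ in \eqref{unitary} solves the same equation, with zero data and source $\lambda V(0)\varphi_N$. Since $V(0)$ is real, differentiation in the interaction picture gives $\frac{\dd}{\dd t}\|r\|^2\leq2\lambda\|r\|\|V(0)\varphi_N\|$. This proves \eqref{unitary}. The same computation gives uniqueness.
\end{proof}

The solution of \eqref{RS} is $\psi=\int\psi^{k_0+\xi/T}\alpha(\dd\xi)$. We define its iterates $\psi_n$ by the same superposition. When $a=1$, we have $Z_\lambda(B)=\mathbf 1_B(k_0+P)\varphi(\tau T)$.

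\subsection{Parameters and notations}
Constants $C$ may depend on $d$, $S$, $\tau$, on the width $R$ of a garden, and on the parameter $K$ below. They do not depend on $T$, on the order $n$, or on the incoming momenta. We write $C_\G$ for a constant that also depends on a given garden. We set $z^+=z$, $z^-=\bar z$ and $\langle b\rangle=(1+b^2)^{1/2}$, and we always assume that $T$ is large.

\section{Gardens}\label{gardens}

\subsection{Structure of gardens}
The equation is linear, so the trees of \cite{DH2} become paths.

\begin{df}
A \emph{garden} $\G$ of width $R$ consists of $R$ paths and a pairing of all their vertices into $n$ \emph{chords}. The $r$-th path has a sign $\zeta_r$ and $n_r\geq0$ ordered vertices, which divide it into segments $(r,0),\dots,(r,n_r)$. The segments $(r,j)$ with $j\geq1$ are called \emph{flights}, and $(r,n_r)$ is the \emph{final} segment. There are $2n$ flights, and each has the sign of its path.

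The garden is \emph{connected} if the chords connect all the paths. A \emph{couple} is a garden with two paths of opposite signs.
\end{df}

Let $p_{0,1},\dots,p_{0,R}$ be incoming momenta. A \emph{decoration} assigns a vector $\kappa_{r,j}\in\R^d$ to each segment, with $\kappa_{r,0}=\zeta_rp_{0,r}$. We require that the jumps of $\kappa$ at the two ends of each chord $c$ are opposite, and denote them by $\pm\ell_c$. The vectors $\ell_c$ parametrize the decorations.

\subsection{Amplitudes of gardens}
Define
\begin{multline}\label{amp}
\M_\G=\prod_r(-i\zeta_r\lambda)^{n_r}\int\dd s\int\prod_cS(\ell_c)\,\dd\ell_c\\
\times\exp\Big(i\sum_r\kappa_{r,n_r}\cdot x_r-i\sum_{r,j}\zeta_rs_{r,j}\omega(\kappa_{r,j})\Big).
\end{multline}
Here the lengths satisfy $s_{r,j}\geq0$ and $\sum_js_{r,j}=t$ for each $r$, and $\dd s$ is Lebesgue measure in the lengths of the flights. By Isserlis' theorem,
\[\E\prod_{r=1}^R\big(\psi_{n_r}^{p_{0,r}}(t,x_r)\big)^{\zeta_r}=\sum_\G\M_\G,\]
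where the sum is over all pairings. The amplitude factors over connected components. Hence the joint \emph{cumulant} of the same variables is the sum over \emph{connected} gardens.

Suppose that $\G$ is connected and $R\geq2$. Choose $R-1$ chords that connect the paths. We may replace their momenta by the outgoing momenta $\kappa_r=\kappa_{r,n_r}$, $r<R$, with Jacobian one. This gives
\begin{equation}\label{pinned}
\M_\G=\int e^{i\sum_r\kappa_r\cdot x_r}\M_\G^\flat(\kappa_1,\dots,\kappa_R)\,\dd\kappa_1\cdots\dd\kappa_{R-1},\qquad\sum_r\kappa_r=\sum_r\zeta_rp_{0,r}.
\end{equation}
The \emph{pinned amplitude} $\M^\flat_\G$ is given by \eqref{amp} with $x_r=0$, with the outgoing momenta fixed, and with integration over the other $n-R+1$ chords. For a connected couple with incoming momenta $k_0$, we write $\M^\flat_\G(k)$ when the outgoing momenta are $(k,-k)$.

The theorems follow from three propositions.

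\begin{prop}\label{single}
For $t\leq\tau T$ we have $|\M_\G|\leq C_\G$ and $|\M_\G^\flat|\leq C_\G T^{R-1}$, uniformly in all positions and momenta.
\end{prop}

\begin{prop}\label{sums}
Fix an integer $K\geq1$. For $n\leq\log T$ and $t\leq\tau T$, uniformly in $p_0$,
\[\|\varphi_n(t)\|^2\leq C^n\big((n!)^{-1/4}+T^{-K}\big).\]
Away from $p_0$, the spectral measure of $\varphi_n(t)$ with respect to $p_0+P$ has a density. This density is bounded by $T$ times the right hand side.
\end{prop}

\begin{prop}\label{limits}
Let $t=\tau T$. For each connected garden, the limits described below exist as $\lambda\to0$, and the indicated series converge absolutely.
\begin{enumerate}
\item Take $x_r=TX_r+z_r$ and $p_{0,r}=k_0+\xi_r/T$. Integrate $\M_\G$ against $\prod_re^{-i\zeta_rTk_0\cdot X_r}\alpha^{\zeta_r}(\dd\xi_r)$. The limits for $R=1$ and $\zeta_1=+$ add up to the mean in Theorem \ref{main1}. The limits for couples add up to the covariance of $\Gamma$. The limit is zero for every other garden with $R\geq2$.
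\item For couples with incoming momenta $k_0$, the limits of $T^{-1}\M_\G^\flat(k_*+q/T)$ add up to $F_{k_*}(q)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorems \ref{main1}--\ref{main3}]
Take $K=2d+2$ and $N=\lfloor8K\log T/\log\log T\rfloor$. Then $C^N=T^{o(1)}$ and $(N!)^{-1/8}=T^{-K+o(1)}$. By \eqref{unitary} and Proposition \ref{sums},
\begin{equation}\label{tiny}
\Big\|\varphi(\tau T)-\sum_{n\leq N}\varphi_n(\tau T)\Big\|\leq T^{\frac12-\frac K2+o(1)}\leq T^{-d}.
\end{equation}
Applying Proposition \ref{sums} to the orders $n_0<n\leq N$, we get
\begin{equation}\label{tail}
\limsup_{\lambda\to0}\ \sup_{p_0}\Big\|\varphi(\tau T)-\sum_{n\leq n_0}\varphi_n(\tau T)\Big\|\leq\sum_{n>n_0}C^n(n!)^{-1/8}.
\end{equation}
The right hand side tends to zero as $n_0\to\infty$. By Minkowski's inequality in $\xi$, the same bound holds, up to a constant, for $\psi-\sum_{n\leq n_0}\psi_n$ at any point.

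For fixed $n_0$, each cumulant of the truncated field is a finite sum over connected gardens. By Proposition \ref{limits}(1) and the method of moments, the truncated field converges to a Gaussian field whose centered part is circular. As $n_0\to\infty$, its mean and covariance tend to those in Theorem \ref{main1}. Together with \eqref{tail}, this proves Theorem \ref{main1}.

Now let $a=1$. For $B\subset Q$, consider the seminorm
\[\|\phi\|_B=T^{\frac{d-1}2}\big\|\mathbf 1_{k_*+B/T}(k_0+P)\phi\big\|\leq\|\phi\|_Q .\]
For large $T$, the set $k_*+Q/T$ does not contain $k_0$, and it has volume $T^{-d}|Q|$. By \eqref{tiny} and the density bound in Proposition \ref{sums}, the estimate \eqref{tail} with $p_0=k_0$ also holds in $\|\cdot\|_Q$, up to a factor $|Q|^{1/2}$. Moreover,
\[\Big\|\sum_{n\leq n_0}\varphi_n(\tau T)\Big\|_B^2=\int_B\sum_\G T^{-1}\M_\G^\flat(k_*+q/T)\,\dd q,\]
where $\G$ runs over the connected couples with $n_1,n_2\leq n_0$. The integrand is bounded by Proposition \ref{single}, and it converges pointwise by Proposition \ref{limits}(2). So it converges in $L^1(Q)$. Letting $n_0\to\infty$ proves Theorem \ref{main2}.

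Theorem \ref{main2} also gives the covariances in Theorem \ref{main3}. By the tail bound in $\|\cdot\|_Q$, it remains to show that the other cumulants of the truncated variables vanish. Their means are zero for large $T$, because $k_*\neq k_0$. A second cumulant without conjugation is also zero for large $T$. Indeed, \eqref{pinned} would require $k_*+k_*'=2k_0$, which is impossible on $\Sp\setminus\{k_0\}$. Finally, by \eqref{pinned} and Proposition \ref{single}, a cumulant of order $R\geq3$ is bounded by a constant times
\[T^{\frac{(d-1)R}2}\cdot T^{-d(R-1)}\cdot T^{R-1}=T^{-(d-1)(\frac R2-1)},\]
which tends to zero.
\end{proof}

\section{Gardens and molecules}\label{molecules}
We treat $\M_\G$ and $\M^\flat_\G$ together, and call these the \emph{free} and \emph{pinned} cases.

\subsection{Flows}
\begin{df}
In the free case, the \emph{molecule} of $\G$ is the graph on the $2n$ vertices of $\G$ and one more vertex $\infty$. Its edges are the chords and the flights, with each final flight ending at $\infty$. In the pinned case, we delete $\infty$ and the final flights. A \emph{flow} is a real function on the oriented edges that is conserved at every vertex.
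\end{df}

The molecule is connected in both cases. The space of flows thus has dimension
\[\chi=n\quad\text{(free case)},\qquad\chi=n-R+1\quad\text{(pinned case)}.\]
We recall a standard fact. The values on a set of edges form coordinates on this space exactly when the set is the complement of a spanning tree. The dual basis then consists of the fundamental cycles, which take the values $0,\pm1$. In particular, two such coordinate systems differ by an integer matrix of determinant $\pm1$.

The $\chi$ chords whose momenta are integrated form one such set. We use them to identify the space of flows with Euclidean $\R^\chi$. For a flight $j$, let $y_j$ be the linear form that evaluates a flow on $j$. In the pinned case, we put $y_j=0$ for the final flights. In each Cartesian component of a decoration, $\kappa_j$ equals $y_j$ plus a constant. Define
\[H(s)=\frac12\sum_j\zeta_js_j\,y_j\otimes y_j,\qquad D(s)=|\det(1+iH(s))|\geq1.\]

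\begin{lem}\label{gauss}
For fixed $s$, the momentum integral in $\M_\G$ or $\M^\flat_\G$ is bounded by $C^nD(s)^{-d/2}$.
\end{lem}

\begin{proof}
We can write
\[S(\ell)=\iint e^{-|\ell-b|^2+i\eta\cdot\ell}\rho(b,\eta)\,\dd b\,\dd\eta\]
with $\rho\in L^1$. To see this, take for $\rho(b,\cdot)$ a constant multiple of the Fourier transform of $S(\ell)e^{-|\ell-b|^2}$. Use this formula for the $\chi$ integrated chords, and ordinary Fourier inversion for the other chords. Then translate each integrated $\ell_c$ by its center $b$.

Up to a factor of modulus one, we obtain a product of $d$ integrals of the form
\[\int_{\R^\chi}\exp\big(-|\ell|^2-i\ell\cdot H\ell+i\beta\cdot\ell\big)\,\dd\ell,\qquad\beta\in\R^\chi.\]
Diagonalizing $H$ shows that each has modulus at most $\pi^{\chi/2}D^{-1/2}$.
\end{proof}

The chords are pairwise disjoint, so a flow that vanishes on all flights is zero. We can therefore fix a set $I$ of $\chi$ flights such that $(y_w)_{w\in I}$ is a basis of linear forms. Let $O$ be the set of the other $2n-\chi$ flights, and write
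\[y_v=\sum_{w\in I}U_{vw}y_w,\qquad v\in O,\qquad U_{vw}\in\{0,\pm1\}.\]
In the coordinates $(y_w)$, the form $1+iH$ becomes $A+iH'$. Here $A$ is positive definite, $\det A=1$, and
\begin{equation}\label{Hprime}
2H'=\operatorname{diag}(\zeta_ws_w)_{w\in I}+U^{\mathsf T}\operatorname{diag}(\zeta_vs_v)_{v\in O}\,U.
\end{equation}

\begin{lem}\label{pivot}
For every $s_O$ we have $\int_{\R^I}D(s)^{-5/4}\,\dd s_I\leq C^n$.
\end{lem}

\begin{proof}
Order $I$, and factor $\det(A+iH')$ into the pivots of Gaussian elimination. By \eqref{Hprime}, the $w$-th pivot has the form $e_w+i\zeta_ws_w/2$, where $e_w$ depends only on $s_O$ and on the $s_{w'}$ with $w'<w$.

This pivot equals $x^*(A+iH')x$, where $x_w=1$, $x_{w'}=0$ for $w'>w$, and the first $w-1$ entries of $(A+iH')x$ vanish. Hence $\operatorname{Re}e_w=x^*Ax\geq a_w$, where $a_w$ is the $w$-th pivot of $A$. Integrating from the last variable to the first gives the bound $C^\chi\prod_wa_w^{-1/4}=C^\chi$.
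\end{proof}

\subsection{The defect}
\begin{df}
The \emph{defect} of a molecule is the largest $h\geq0$ for which there are sets $J\subset O$ and $I_1,I_2\subset I$, each of size $h$, such that $I_1\cap I_2=\varnothing$ and both submatrices $U_{J,I_1}$ and $U_{J,I_2}$ are invertible.
\end{df}

If such sets exist for $h$, they exist for $h-1$: remove one row, and then a suitable column from each submatrix.

\begin{prop}\label{gain}
Let $t\leq\tau T$ and $n\geq1$. If the defect is at least $h\geq0$, then the amplitude, free or pinned, is bounded by
\[\frac{C^n}{n!}\,T^{n-\chi}\big(Cn^2T^{-1/4}\big)^h.\]
\end{prop}

\begin{proof}
Choose $J,I_1,I_2$ of size $h$. Since $I_1$ and $I_2$ are disjoint, the minor of $2H'$ with rows $I_1$ and columns $I_2$ does not involve $s_I$. By the Cauchy--Binet formula, it equals
\[\Pi(s_O)=\sum_{J'\subset O,\ |J'|=h}\det U_{J',I_1}\det U_{J',I_2}\prod_{v\in J'}\zeta_vs_v.\]
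This polynomial is affine in each variable. Its coefficient of $\prod_{v\in J}s_v$ is a nonzero integer.

The fundamental cycles have norm at most $\sqrt n$ in $\R^\chi$, and the product of any $h$ singular values of $H$ is at most $D$. Hence $|\Pi|\leq(2n)^hD$. Since $d\geq3$, we get
\[D^{-d/2}\leq(2n)^{h/4}\,|\Pi(s_O)|^{-1/4}\,D^{-5/4}.\]
First integrate in $s_I$, using Lemma \ref{pivot}. Next integrate in the variables $s_v$, $v\in J$, one at a time, using
\[\int_0^{\tau T}|bs+b'|^{-1/4}\,\dd s\leq CT^{3/4}|b|^{-1/4}.\]
This gives a factor $(CT^{3/4})^h$. Let $l=2n-\chi$, so that $n\leq l\leq2n$. The remaining $l-h$ variables lie in a simplex of volume
\[\frac{(R\tau T)^{l-h}}{(l-h)!}\leq\frac{C^n(2n)^hT^{l-h}}{n!}.\]
Multiplying by $\lambda^{2n}=T^{-n}$ and using Lemma \ref{gauss} completes the proof.
\end{proof}

The case $h=0$ proves Proposition \ref{single}; the case $n=0$ is trivial.

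\section{Counting couples of small defect}\label{counting}

\begin{lem}\label{disjoint}
If the defect is at most $h$, then there are at least $\chi-12h$ nonzero flows such that no flight belongs to the supports of two of them.
\end{lem}

\begin{proof}
Take $J,I_1,I_2$ of maximal size. Let $\mathcal W$ be the span of the $y_j$ with $j\in J\cup I_1\cup I_2$, so that $\dim\mathcal W\leq3h$.

Fix $v\in O\setminus J$. For $i=1,2$, subtract from $y_v$ a combination of the forms $(y_j)_{j\in J}$ to obtain a form $y^{(i)}$ whose coordinates in $I_i$ vanish. Suppose that $y^{(1)}$ and $y^{(2)}$ have nonzero coordinates at $w_1$ and $w_2$ respectively, where $w_1\neq w_2$ lie outside $I_1\cup I_2$. Then we could add $v,w_1,w_2$ to $J,I_1,I_2$, which contradicts maximality. So one of $y^{(1)},y^{(2)}$ has at most one nonzero coordinate outside $I_1\cup I_2$.

It follows that for every flight $j$ there are $w(j)\in I$ and $c_j\in\R$ such that
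\begin{equation}\label{parallel}
y_j-c_jy_{w(j)}\in\mathcal W.
\end{equation}
We take $w(j)=j$ and $c_j=1$ if $j\in I$, and we take $c_j=0$ if $y_j=0$.

For $w\in I$, define $f_w(j)=c_j\mathbf 1_{w(j)=w}$ on flights, and extend it by zero to the segments $(r,0)$. These functions are nonzero and have disjoint supports. For a chord $c$ and a function $f$ on segments, let $\partial_cf$ be the sum of the jumps of $f$ at the two ends of $c$. The function $f_w$ extends to a flow exactly when $\partial_cf_w=0$ for all $c$.

For each $c$, the vector $(\partial_cf_w)_{w\in I}$ has at most four nonzero entries. The function $j\mapsto y_j$ satisfies $\partial_cy=0$, so \eqref{parallel} gives $\sum_w(\partial_cf_w)y_w\in\mathcal W$. These vectors therefore span a space of dimension at most $3h$. Choosing a basis among them, we see that they all vanish outside one set of at most $12h$ indices. For every other index $w$, the function $f_w$ extends to a flow.
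\end{proof}

\begin{prop}\label{count}
Among the couples with $n$ vertices on each path, at most $C_h^n(n!)^{3/4}$ have defect at most $h$. This holds for both the free and the pinned molecules.
\end{prop}

\begin{proof}
There are $2n$ flights, and $\chi\geq n-1$. Among the flows in Lemma \ref{disjoint}, the number supported on at most two flights is therefore at least
\[\tfrac12\big(3(\chi-12h)-2n\big)\geq\tfrac12(n-3)-18h.\]
The support of each of these flows contains a cycle with at most two flights.

Number the vertices $1,\dots,2n$, going forward along the first path and backward along the second. Each flight joins consecutive vertices, except that the final flights join $n$ to $n+1$ through $\infty$. Since the chords are disjoint, each of our cycles has one of two forms:
\begin{itemize}
\item it has one chord $\{e,e'\}$, with $1\leq e'-e\leq2$;
\item it has two chords $\{e-1,e''\}$ and $\{e,e'\}$, with $e<e',e''$ and $|e'-e''|=1$.
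\end{itemize}
In either case, call the left endpoint $e$ \emph{predictable}. Once the partners of the earlier left endpoints are known, there are at most four choices for the partner of $e$.

The vertex $e$ is an endpoint of a flight in its cycle, and each vertex meets at most two flights. Hence there are at least $n/4-9h-1$ predictable vertices. To specify the pairing, choose the set of left endpoints, then the predictable ones among them, and then the partners from left to right. The number of choices is at most
\[C^n(2n)^{3n/4+9h+1}\leq C_h^n(n!)^{3/4}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{sums}]
The quantity $\|\varphi_n(t)\|^2$ is the sum of $\M_\G$ over the couples with $n$ vertices on each path. In the spectral measure, the disconnected couples contribute only an atom at $p_0$. The connected ones contribute the density $\sum_\G\M_\G^\flat$.

For couples of defect less than $5K$, use Proposition \ref{count} and Proposition \ref{gain} with $h=0$. Their total contribution is at most $T^{n-\chi}C^n(n!)^{-1/4}$. There are at most $2^nn!$ other couples. For these, use Proposition \ref{gain} with $h=5K$, noting that $(Cn^2T^{-1/4})^{5K}\leq T^{-K}$ when $n\leq\log T$. Finally, $n-\chi$ equals $0$ in the free case and $1$ in the pinned case.
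\end{proof}

\section{The leading gardens}\label{leading}
In this section we prove Proposition \ref{limits}. Fix a connected garden $\G$; in the pinned case it is a couple. We call $\G$ \emph{negligible} if its amplitude is $o(T^{n-\chi})$, uniformly in the positions and momenta.

\subsection{Classification}
A \emph{gate} is a chord joining two consecutive vertices of a path. A \emph{ladder} with $m\geq1$ rungs is a couple with $m$ vertices on each path, in which the $j$-th vertices are paired. In a \emph{reversed ladder}, where $m\geq2$, the $j$-th vertex is paired with the $(m+1-j)$-th. Let $\G'$ be obtained by deleting the gates of $\G$ and their endpoints.

\begin{lem}\label{classify}
Suppose that $\G$ is not negligible. In the free case, $\G'$ is a ladder or a single path without vertices. In the pinned case, $\G'$ is a ladder or a reversed ladder.
\end{lem}

\begin{proof}
By Proposition \ref{gain}, the defect is zero. So each row of $U$ has at most one nonzero entry. The flights with $y_j\neq0$ then split into $\chi$ \emph{classes} $\mathcal C_w=\{j:y_j=\pm y_w\}$, $w\in I$. The class $\mathcal C_w$ is the set of flights in the fundamental cycle of $w$. The matrix $2H'$ is diagonal, with entries $b_w=\sum_{j\in\mathcal C_w}\zeta_js_j$. Hence
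\begin{equation}\label{dominate}
D(s)\geq C_\G^{-1}\prod_{w\in I}\langle b_w\rangle.
\end{equation}

Suppose that some class has at least two flights, all of the same sign. One of them, say $v$, lies in $O$. Since the lengths are nonnegative, \eqref{dominate} gives $D\geq C_\G^{-1}s_v$. The proof of Proposition \ref{gain} then gains a factor $T^{-1/4}$, so $\G$ is negligible. Thus every class either is a single flight or contains both signs.

The classes with a single flight are exactly the flights under gates. The two segments on either side of a gate carry the same form. Deleting the gates therefore leaves $\chi(\G')$ classes, each containing both signs. The molecule of $\G'$ has exactly $2\chi(\G')$ flights, in both the free and the pinned case. It follows that each class of $\G'$ consists of one positive and one negative flight, and that no flight of this molecule has $y_j=0$.

In the pinned case, the two paths of $\G'$ thus have the same number $m$ of vertices. The cycle of each class consists of its two flights and of two chords joining their endpoints. So consecutive vertices of the first path are paired with consecutive vertices of the second. The pairing is then the identity or the reversal.

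In the free case, suppose that $\G'$ has a vertex, and take a final flight. Its cycle passes through $\infty$. So the other flight in its class is the final flight of a path of opposite sign. The two flights carry opposite forms, and the last vertices of the two paths are paired. The two preceding segments then also carry opposite forms. If these forms vanish, both paths are exhausted. If not, the two segments form a class, and its cycle pairs the two preceding vertices. By induction the two paths form a ladder. By connectedness there is no other path.
\end{proof}

\subsection{Ladders}
Let $\G$ be one of the gardens left by Lemma \ref{classify}. A segment of $\G'$ will be called a \emph{leg}. In $\G$, a leg consists of $g+1$ segments separated by $g$ gates, for some $g\geq0$.

We use the $\chi$ numbers $b_w$ as integration variables in place of the $s_w$, $w\in I$. Up to sign, these are the lengths under the gates and the differences in length between matched legs. We divide the other $2n-\chi$ lengths by $T$. Together with $\lambda^{2n}$, this produces the factor $T^{n-\chi}$.

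The rescaled lengths lie in a bounded set. By Lemma \ref{gauss} and \eqref{dominate}, the momentum integral is bounded by the integrable function $C_\G\prod_w\langle b_w\rangle^{-d/2}$. By dominated convergence, we may therefore let $T\to\infty$ with the new variables fixed. Matched legs have the same rescaled length in the limit. We use three elementary facts to evaluate the result.

\begin{itemize}
\item For a Schwartz function $f$, Fourier inversion gives
\[\int_\R\Big(\int f(p)e^{-ib\omega(p)}\,\dd p\Big)\dd b=2\pi\int f(p)\delta(\omega(p))\,\dd p.\]
We apply this first, with the lengths under the gates fixed. It places the momenta of matched legs on $\Sp$, and turns each factor $S(p_j-p_{j-1})\,\dd p_j$ into $\sigma(p_{j-1},\dd p_j)$.
\item Since $S$ is radial, a gate on a leg with momentum in $\Sp$ contributes $-\Theta$ on a positive path, and $-\overline\Theta$ on a negative path.
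\item The positions of $g$ gates on a leg of rescaled length $u$ have volume $u^g/g!$.
\end{itemize}
The sum over all insertions of gates thus multiplies a positive path by $e^{-\Theta\tau}$, and a couple by $e^{-\nu\tau}$. These sums converge absolutely. So does the sum over the number of rungs, since $\sigma$ has finite mass and the lengths lie in a simplex.

\begin{proof}[Proof of Proposition \ref{limits}(1)]
By Proposition \ref{single}, we may take the limit with the $\xi_r$ fixed. For a single path, the phase that remains in the limit is $k_0\cdot z+\xi\cdot(X-\tau k_0)$. Integrating in $\xi$ and summing over gates gives $e^{-\Theta\tau}a(X-\tau k_0)e^{ik_0\cdot z}$.

For a ladder, write the momenta of the $j$-th legs as $p_j+\xi/T$ and $-(p_j+\xi'/T)$, with $p_0=k_0$. Let $u_j$ be their common rescaled length in the limit, and let $b_j$ be the difference of their lengths. If the two observation points are $TX+z$ and $TX+z'$, then the phase, apart from the gates, tends to
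\[p_m\cdot(z-z')+(\xi-\xi')\cdot\Big(X-\sum_{j=0}^mu_jp_j\Big)-\sum_{j=1}^mb_j\omega(p_j).\]
Integrating in $b_j$, $\xi$ and $\xi'$, and summing over gates, we obtain the $m$-th term of \eqref{fsc} with $h(p)=e^{ip\cdot(z-z')}$.

If the macroscopic points are $X\neq X'$, the phase also contains $Tp_m\cdot(X-X')$. The momentum integral then tends to zero by the Riemann--Lebesgue lemma. All other connected gardens are negligible by Lemma \ref{classify}.
\end{proof}

\subsection{Reversed ladders and the peak}
\begin{proof}[Proof of Proposition \ref{limits}(2)]
Let $k=k_*+q/T$, so that $T\omega(k)\to k_*\cdot q$. First consider a ladder with $m$ rungs. The legs $1,\dots,m-1$ are matched. Let $u_1,\dots,u_{m-1}$ be their rescaled lengths, and let $\theta=\sum_ju_j$.

The final legs are not matched. Their rescaled lengths $u,u'$ vary independently in $[0,\tau-\theta]$, and they contribute
\[\int_0^{\tau-\theta}\!\!\int_0^{\tau-\theta}e^{-i(u-u')k_*\cdot q}\,\dd u\,\dd u'=W(\tau-\theta,k_*\cdot q).\]
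The last rung contributes $S(k_*-p_{m-1})$. Summing over gates and over $m\geq1$, we obtain \eqref{profile} without the cosine.

Now consider a reversed ladder. The second path receives the same momentum transfers in the opposite order. If the $j$-th leg of the first path has momentum $p_j$, then the $(m-j)$-th leg of the second has momentum $p_j-\Delta$, where $\Delta=k_0+k$. These two legs are matched. If their lengths are $s$ and $s'$, their phase is
\[-s\,\omega(p_j)+s'\omega(p_j-\Delta)=-(s-s')\omega(p_j)-s'\Delta\cdot p_j+\tfrac12s'|\Delta|^2.\]

If $k_*\neq-k_0$, then $|s'\Delta|\to\infty$ for almost every value of the rescaled lengths. The limit is zero by the Riemann--Lebesgue lemma.

If $k_*=-k_0$, then $\Delta=q/T$, and the last two terms tend to $-u_jq\cdot p_j$. So the reversed ladder has the same limit as the ladder, with the additional factor $e^{-iq\cdot Y}$, where $Y=\sum_ju_jp_j$. The substitution $(p_j,u_j)\mapsto(-p_{m-j},u_{m-j})$ preserves the weight in the definition of $\mathfrak m_{-k_0}$. It fixes $\theta$ and changes the sign of $Y$. We may therefore replace $e^{-iq\cdot Y}$ by $\cos(q\cdot Y)$. Summing over gates and over $m\geq2$ gives the remaining term of \eqref{profile}.
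\end{proof}

This completes the proofs of Theorems \ref{main1}--\ref{main3}.

\end{document}
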